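# Random walks on hyperbolic groups without ratio limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely supported random walk on a torsion-free hyperbolic group whose transition probabilities have no ratio limit. They therefore satisfy no local limit theorem, whatever the normalisation. For the same walk, the return probability has no polynomial exponent, the spectral radius is not differentiable, and the large deviation rate function of the word length has an affine piece. In the other direction, we prove a quasi-polynomial lower bound valid on every hyperbolic group.

## 1. Introduction

Let $\Gamma$ be a non-elementary word-hyperbolic group and $\mu$ a finitely supported probability measure on $\Gamma$. We write $\gamma_n$ for the product of $n$ independent elements of law $\mu$, and $p_n(x)=\mathbb P(\gamma_n=x)$. We call $\mu$ **admissible** if its support generates $\Gamma$ as a semigroup and $p_n(\mathrm{id})>0$ for all large $n$. Its **spectral radius** is $\rho=\lim p_n(\mathrm{id})^{1/n}$.

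Boulanger, Mathieu, Sert and Sisto [BMSS, Theorem 1.1] proved that, for any word length, $|\gamma_n|/n$ satisfies a large deviation principle with a convex rate function $I$ which vanishes only at the rate of escape. They ask whether $I$ is strictly convex, and whether it is analytic [BMSS, Question C.1]. Corso [Co] asks about strict convexity for free products.

This article is about deviations to speed zero, where $I(0)=-\ln\rho$. The expected refinement of the large deviation principle there is the local limit theorem
$$p_n(x)\sim C(x)\,\rho^n n^{-3/2}.\tag{1.1}$$
Lalley [La] proved it on free groups. For symmetric measures, it is due to Gouëzel and Lalley [GL] on cocompact Fuchsian groups and to Gouëzel [G1] on all hyperbolic groups. Gouëzel and Lalley expected (1.1) to hold without symmetry, and pointed out that even polynomial bounds were unknown in that case.

A much weaker statement is the **ratio limit property**: $p_n(x)/p_n(\mathrm{id})$ converges for every $x$. It follows from any asymptotic formula $p_n(x)\sim C(x)a_n$. It holds for symmetric walks on all amenable groups [Av], and it is the starting point of the theory of ratio-limit boundaries [W2, DDG].

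### 1.1. Main results

We show that hyperbolicity does not even guarantee this property.

**Theorem 1.1.** *There are a torsion-free hyperbolic group $\Gamma$ and a finitely supported admissible probability measure $\mu$ on $\Gamma$ with the following properties.*

1. *For some $x\in\Gamma$, the sequence $p_n(x)/p_n(\mathrm{id})$ has no limit. More precisely, for some $S_1\subset\operatorname{supp}\mu$,*
$$\liminf_{n\to\infty}\mathbb P(\gamma_1\in S_1\mid\gamma_n=\mathrm{id})\le\tfrac1{10},\qquad \limsup_{n\to\infty}\mathbb P(\gamma_1\in S_1\mid\gamma_n=\mathrm{id})\ge\tfrac9{10}.$$
2. *The sequence $\ln(\rho^{-n}p_n(\mathrm{id}))/\ln n$ has no limit.*

Thus (1.1) cannot be repaired by changing the exponent, or by replacing $n^{-3/2}$ with any other sequence, and the random walk bridges have no local limit. The group is explicit, with nine generators and eight relators. The oscillation in item 2 can be made arbitrarily large without changing $\Gamma$ or the support.

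The same example answers the question on the rate function negatively, in the most classical setting.

**Theorem 1.2.** *The measure in Theorem 1.1 can be chosen with two further properties.*

1. *The spectral radius, as a function on the probability measures with the same support, is not differentiable at $\mu$.*
2. *For the word length defined by $\operatorname{supp}\mu$ and its inverse, the rate function $I$ is affine on an interval $[0,\alpha_0]$ with $\alpha_0>0$. It is neither strictly convex nor analytic on the interior of its effective support.*

By contrast, the entropy and the rate of escape depend analytically on $\mu$ on every hyperbolic group [G2].

### 1.2. A bound for all walks

The following proposition limits how small the return probability can be.

**Proposition 1.3.** *Let $\mu$ be finitely supported and admissible on a hyperbolic group. There is $C$ such that every interval $[N,4N]$ with $N$ large contains an $n$ with $p_n(\mathrm{id})\ge\rho^nn^{-C}$, and such that $p_n(\mathrm{id})\ge\rho^ne^{-C\ln^2n}$ for all large $n$.*

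We do not obtain a polynomial lower bound for every $n$; see Question B.1.

## 2. Detailed presentation of the article

### 2.1. The group

Let $F$ be the free group on $a,b$. Put $Q=1001$, $L=6Q^2+1$ and $\ell=20Q$. Define an endomorphism of $F$ by
$$\varphi_0(a)=a\prod_{0<|i-3Q|\le Q}(b^{i-1}a),\qquad \varphi_0(b)=b\prod_{|i-6Q|<Q/2}(ab^{i-1}),$$
with $i$ increasing. Let $\varphi_1$ be its conjugate by the exchange of $a$ and $b$. Each of the four words $\varphi_c(x)$ has length $L$, and begins and ends with $x$. We set
$$H=\langle a,b,t_0,t_1\mid t_cxt_c^{-1}=\varphi_c(x),\ c\in\{0,1\},\ x\in\{a,b\}\rangle,\qquad \Gamma=H*H*\mathbb Z.$$
On $H$ we use the **heavy** steps $a,b,ab$ and the **light** steps $a^{-1},b^{-1},t_0^{\pm1},t_1^{\pm1}$. Together they form a set $S$.

### 2.2. A family of critical weights

An **itinerary** is a binary sequence $\mathbf c=c_1c_2\dots$ obtained by concatenating, for $i=2,3,\dots$, one of the two blocks $0^i1$ and $01^i$. Itineraries form a Cantor set $\mathcal C$. An itinerary is **expensive** if it eventually uses only blocks $0^i1$, and **cheap** if it eventually uses only blocks $01^i$. Both kinds are dense in $\mathcal C$. An itinerary has exactly one maximal run of each length $i\ge2$. Consequently,
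$$\text{a factor of }\mathbf c\text{ starting at position }h\text{, of length at least }10\sqrt h\text{, occurs nowhere else in }\mathbf c.\tag{2.1}$$

A **weight** is a finitely supported non-negative function on a group. Most of the work goes into the following statement.

**Proposition 2.1.** *There is an integer $P_0$ such that, for every integer $P\ge P_0$, there is a compact set $\mathcal K\subset\mathcal C\times(0,\infty)^S$ which projects onto $\mathcal C$ and whose elements $(\mathbf c,\nu)$ satisfy:*

1. $\sum_n n\,\nu^{*n}(\mathrm{id})\le1/100$;
2. *if $\mathbf c$ is cheap, then $\sum_n n^{P_0}\nu^{*n}(\mathrm{id})=\infty$;*
3. *if $\mathbf c$ is expensive, then $\sum_n n^{P}\nu^{*n}(\mathrm{id})<\infty$.*

Section 4 deduces both theorems from it. We make the two copies of $H$ critical simultaneously and let them take turns in carrying the long loops. The idea that one free factor can govern the return probability goes back to Cartwright [Ca]; see [CG, DPT] for its development. In those works the governing subgroups are typically abelian of high rank. Here their role is played by exponentially distorted lines.

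### 2.3. Where the weights come from

For a binary word $\alpha=\alpha_1\dots\alpha_k$, put $t_\alpha=t_{\alpha_1}\cdots t_{\alpha_k}$ and $\varphi_\alpha=\varphi_{\alpha_1}\circ\dots\circ\varphi_{\alpha_k}$. The word $\varphi_\alpha(a)=t_\alpha at_\alpha^{-1}$ has $L^k$ heavy letters, yet $2k+1$ light steps close it into a loop.

In Section 6 we tune $\nu(a)$ and $\nu(b)$ so that the paths along $\varphi_\alpha(a)$ have total weight of order one when $\alpha$ is a prefix of $\mathbf c$, and rapidly vanishing weight once $\alpha$ leaves $\mathbf c$. This is a shooting argument of the kind used for hierarchical models [BS]. We make $t_0$ much lighter than $t_1$, so the itinerary dictates the cost of long loops.

The difficulty is to show that nothing else creates long loops. Section 5 does this by compressing a path to a *skeleton* whose length is controlled by its light steps. Property (2.1) is essential there: it prevents a path from switching cheaply between parallel copies of the favoured line.

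Section 3 contains the preliminaries, two of which are proved in Appendix A. Appendix B proves Proposition 1.3.

## 3. First definitions and preliminary remarks

### 3.1. Paths

A **path** $\omega$ is a finite word in the steps. Its **value** is the product of its steps, and $\nu(\omega)$ is the product of their weights. A **loop** is a path of trivial value.

We identify elements of $F$ with reduced words, and $|\cdot|$ denotes the number of letters of a word or of steps of a path. A **positive word** is a non-empty word in $a,b$. The letters $a^{\pm1},b^{\pm1}$ are **horizontal**. Distances in $H$ refer to the generators $a,b,t_0,t_1$. Constants $C$ may change from line to line.

### 3.2. Basics on the group $H$

We call the words $\varphi_c(x)^{\pm1}$ **cells**. No word of length $\ell$ occurs at two different places in the cells. Indeed, in $\varphi_0(a)$ or $\varphi_0(b)$ such a word contains some $ab^{i-1}a$, which locates it, and $\varphi_1$ is symmetric. The presentation of $H$ therefore satisfies $C'(1/6)$, so $H$ and $\Gamma$ are hyperbolic. Each $\varphi_c$ sends reduced words to reduced words. Hence $H$ is a multiple HNN extension of $F$, and $H$ and $\Gamma$ are torsion-free.

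The vertices of the Bass–Serre tree are the cosets $gF$, which we call **nodes**. Each node is a copy of the Cayley tree of $F$. The edge from $gF$ to $gt_cF$ points upwards and has label $c$. From each node there is exactly one downward edge with each label.

Suppose that two segments in a node read $\varphi_c(g)$ and $\varphi_{c'}(g')$ and share $3\ell$ letters. Then some $\ell$ consecutive common letters lie inside one cell of each. This gives the following property.

**(R)** *We have $c=c'$, the two subdivisions into cells are aligned, and any cell of one segment having $\ell$ letters in the other is a cell of both. In particular the segments correspond to the same upward edge.*

Sending $a,b$ to $\xi\mapsto\xi+1$ and $t_0,t_1$ to $\xi\mapsto L\xi$ defines a homomorphism to the affine group. We write the image of $g$ as $\xi\mapsto L^{\operatorname{ht}(g)}\xi+\operatorname{pos}(g)$ and call $\operatorname{ht}(g)$ the **height**. A positive letter read at height $h$ increases $\operatorname{pos}$ by $L^h$.

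**Lemma 3.1.** *Let a word of length $n$ go down an edge $\mathfrak e$, stay on the lower side of $\mathfrak e$, and come back up. Then its value $g\in F$ satisfies $|g|\le n$.*

**Proof.** We use induction on $n$. The word is $t_c^{-1}wt_c$, where $w$ has value $\varphi_c(g)$. Split $w$ into horizontal letters and excursions from the lower node of $\mathfrak e$. The segments joining the endpoints of these parts cover the segment $\varphi_c(g)$. A letter covers at most one letter of it. A downward excursion covers at most its own length, by induction. An upward excursion uses an edge other than $\mathfrak e$, so it covers fewer than $3\ell$ letters by (R). Hence $L|g|\le3\ell n$. ∎

### 3.3. Towers

A **tower** is a non-empty word of the form
$$\sigma=u_0\,(t_{e_1}\sigma_1t_{e_1}^{-1})\,u_1\cdots(t_{e_r}\sigma_rt_{e_r}^{-1})\,u_r,\qquad r\ge0,\tag{3.1}$$
where the $u_i$ are positive or empty words, $e_i\in\{0,1\}$, and the $\sigma_i$ are towers. Its value is a positive word. Its starting node is its **base**.

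The subwords $t_e\sigma't_e^{-1}$ occurring in this recursive description are its **arches**. An arch lies over an edge of the tree. Its **span** is the positive segment joining the ends of $\sigma'$ in the upper node. The **address** of an arch or of a horizontal letter is the list of labels of the arches containing it, starting from the outermost. An arch contains itself.

A tower is **reduced** if it is freely reduced and has no cell as a subword.

**Lemma 3.2.** *Let (3.1) be reduced, with value $W$. A subword of $W$ which is also a subword of some $\varphi_c(g)$ meets each $u_i$ in fewer than $2L$ letters. It shares $3\ell$ letters with the value of at most one of the $r$ outer arches.*

**Proof.** The first claim holds because $u_i$ contains no cell. If the second failed, it would fail for two consecutive arches. By (R) both would have label $c$, and the word $u_i$ between them would be empty or a product of cells. Neither is possible. ∎

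**Lemma 3.3.** *There is $C$ such that every subword of a reduced tower has length at most $C$ times the distance between its endpoints.*

### 3.4. Polygons

We need the following variant of Olshanskii's polygon lemma [Ol].

**Lemma 3.4.** *Consider a broken geodesic with $N$ sides in the Cayley graph of $H$. Each side has an initial segment, its **inward part**, with the following properties.*

1. *The total length equals the distance between the endpoints plus twice the total inward length.*
2. *Outside an exceptional set of length at most $CN$, the inward parts are covered by segments called **ladders**. Each ladder is matched with a segment of an earlier side, run in the opposite direction, and matched points are at distance at most $C$. All these segments have disjoint interiors.*
3. *Each ladder can be charged to one of its two sides so that no side is charged more than twice.*

## 4. Proof of the main theorems

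In this section we assume Proposition 2.1 and fix $P>P_0+2$.

### 4.1. Two critical factors

Take $(\mathbf c^1,\nu_1),(\mathbf c^2,\nu_2)\in\mathcal K$ and place $\nu_1,\nu_2$ on the two copies of $H$. Let $S_1$ be the support of $\nu_1$. On the third factor $\langle z\rangle$, put $\nu_3(z^{\pm1})=1/100$. The series $g_i(r)=\sum\nu_i^{*n}(\mathrm{id})r^n$ all satisfy $g_i'(1)\le1/100$. Set
$$\bar g=1+\sum_i(g_i(1)-1),\qquad\lambda_i=g_i(1)/\bar g\le1,\qquad\nu=\sum_i\lambda_i\nu_i.$$
By item 1 of Proposition 2.1, $\nu$ depends continuously on $(\nu_1,\nu_2)$. Put $q_n=\nu^{*n}(\mathrm{id})$ and $g(r)=\sum q_nr^n$. Let $\beta_n$ be the proportion of $q_n$ carried by loops whose first step is in $S_1$.

**Lemma 4.1.** *We always have $\sum nq_n<\infty$. Moreover:*

1. *if $\mathbf c^1$ is cheap and $\mathbf c^2$ is expensive, then $\beta_n>9/10$ infinitely often, and $q_n>n^{-P_0-2}$ infinitely often;*
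2. *if $\mathbf c^1$ is expensive and $\mathbf c^2$ is cheap, then $\beta_n<1/10$ infinitely often;*
3. *if both are expensive, then $q_n<n^{-P}$ for all large $n$.*

**Proof.** Define $\Psi_i$ on $[0,g_i(1)]$ by $\Psi_i(rg_i(r))=g_i(r)-1$. It is analytic on $[0,g_i(1))$ and satisfies $0\le\Psi_i'\le1/100$. Let $f_i$ be the generating series of the loops whose first step lies in the $i$-th factor. We use the classical identities [W1, §9]
$$f_i(r)=\Psi_i(\lambda_irg(r)),\qquad g=1+f_1+f_2+f_3.\tag{4.1}$$
To check the first one as formal series, let $U_i$ count the first-return loops whose first step is outside the $i$-th factor, and put $\zeta_i=\lambda_ir/(1-U_i)$. Inserting such loops into loops of that factor gives $g=g_i(\zeta_i)/(1-U_i)$. Also $g=1+f_i+U_ig$. Hence $f_i=g_i(\zeta_i)-1$ and $\zeta_ig_i(\zeta_i)=\lambda_irg$.

For $r\in[0,1]$, the map $y\mapsto1+\sum\Psi_i(\lambda_iry)$ is a contraction of $[1,\bar g]$. Its fixed point is continuous in $r$, analytic on $[0,1)$, and equal to $\bar g$ at $r=1$. By Pringsheim's theorem it equals $g(r)$ on $[0,1)$. Differentiating (4.1) shows inductively that $g$ has bounded derivatives up to any order for which all the $g_i$ do. This gives the first assertion and item 3.

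In case 1, let $p\in[2,P_0]$ be the least order with $g_1^{(p)}(1^-)=\infty$. As $r\to1$, differentiating $p$ times gives
$$(1-r\Psi_1')\,g_1^{(p)}=\Psi_1^{(p)}\,((rg_1)')^p+O(1),$$
$$\Big(1-r\sum\lambda_i\Psi_i'\Big)\,g^{(p)}=\Psi_1^{(p)}\,(\lambda_1(rg)')^p+O(1).$$
The first identity shows that $\Psi_1^{(p)}\to+\infty$ at $g_1(1)$. The second then shows that $g^{(p)}\to+\infty$, so $\sum n^{P_0}q_n=\infty$. On the other hand, $f_2^{(p)}+f_3^{(p)}\le g^{(p)}/50+O(1)$. This is incompatible with $1-\beta_n\ge1/10$ for all large $n$. Item 2 is symmetric. ∎

### 4.2. Proof of Theorem 1.1

Fix $N$ and one of the four strict inequalities in Lemma 4.1. Consider the pairs $(\mathbf c^1,\mathbf c^2)$ such that, for every choice of $\nu_1,\nu_2$ above them in $\mathcal K$, this inequality holds for some $n\ge N$. This set is open because $\mathcal K$ is compact, and it is dense by the lemma. By Baire's theorem, there are $\nu_1,\nu_2$ for which all four inequalities hold infinitely often.

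Normalise $\nu$ to a probability measure $\mu$. It is admissible, since there are loops of lengths $2$ and $3$. The sequence $q_n$ is bounded and exceeds $n^{-P_0-2}$ infinitely often, so $p_n(\mathrm{id})=\rho^nq_n$. Item 2 follows.

We have $\beta_n=\mathbb P(\gamma_1\in S_1\mid\gamma_n=\mathrm{id})$, and
$$\beta_{n+1}=\frac{\sum_{s\in S_1}\mu(s)\,p_n(s^{-1})/p_n(\mathrm{id})}{\sum_{s}\mu(s)\,p_n(s^{-1})/p_n(\mathrm{id})}.$$
The denominator equals $p_{n+1}(\mathrm{id})/p_n(\mathrm{id})$, whose only possible limit is $\rho$. If all the ratios had limits, $\beta_n$ would converge. This proves item 1. ∎

### 4.3. Proof of Theorem 1.2

Multiply $\nu(z^{\pm1})$ by $w^{\pm1}$, with $w$ large, before normalising. The weight of every loop is unchanged, so Theorem 1.1 still holds.

For item 1, multiply the weights on $S_1$ by $e^s$. By cyclic symmetry, a loop of length $n$ has on average $n\beta_n$ steps in $S_1$. By Jensen's inequality, the new total weight of these loops is at least $q_ne^{sn\beta_n}$. Its exponential growth rate is thus at least $\max(9s/10,s/10)$, and it vanishes at $s=0$. It is not differentiable there. Normalisation adds only a smooth function of $s$.

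For item 2, let $\phi(x)$ be the weight of the paths stopped on first reaching $x$. It is multiplicative over the syllables of $x$ in $(H*H)*\langle z\rangle$, and $\phi(z^{\pm k})=\phi(z^{\pm1})^k$. Closing paths into loops and using $\sum nq_n<\infty$, we get
$$\sum_{\omega\text{ of value }x}(1+|\omega|)\,\nu(\omega)\le C^{|x|+1}.\tag{4.2}$$
For $x\in H*H$, the constant can be taken independent of $w$. Consider
$$E_1(s)=\sum_{x\in H*H,\ x\ne\mathrm{id}}\phi(x)e^{-s|x|},\qquad E_2(s)=\sum_{k\ne0}\phi(z^k)e^{-s|k|}.$$
For $w$ large, $E_2$ blows up at $\ln\phi(z)$, which is positive and as large as we wish. We may then choose $s>\ln\phi(z)$ with $E_1(s)E_2(s)=1$, and so large that (4.2), multiplied by $e^{-s|x|}$, is summable over $H*H$.

For $s'>s$, the sum $\sum_{n,x}\nu^{*n}(x)e^{-s'|x|}$ is finite. Hence $I(\alpha)\ge-\ln\rho-s\alpha$ for all $\alpha\ge0$. Equality holds at $\alpha=0$, because $p_n(\mathrm{id})^{1/n}\to\rho$.

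Now consider the first-passage paths $\omega$ to the two-syllable elements $x=x'z^k$. The weights $\nu(\omega)e^{-s|x|}$ form a probability law on them, with $\mathbb E|\omega|<\infty$. Put $\alpha_0=\mathbb E|x|/\mathbb E|\omega|>0$. Concatenation of such paths is injective and adds the lengths $|x|$. The law of large numbers therefore gives, along a sequence of $n$,
$$\nu^{*n}\{x:|x|=\alpha_0n+o(n)\}\ge e^{s\alpha_0n-o(n)}.$$
So equality also holds at $\alpha_0$, and by convexity on $[0,\alpha_0]$. Finally, $I$ is finite on $[0,1]$, non-negative, and vanishes only at the rate of escape, which lies in $(0,1)$. It is thus not affine on $(0,1)$, and cannot be analytic there. ∎

## 5. Skeletons

This section is deterministic. We fix $\mathbf c\in\mathcal C$ and an integer $J\ge1$. The constants $C$ depend on neither.

### 5.1. Definitions and statements

The **defect** of an address $\alpha$ is the number of symbols left after removing its longest common prefix with $\mathbf c$. A **tile** is a word $\varphi_\alpha(x)$, with $x\in\{a,b\}$, together with an address $\alpha$ of defect at most $J$. Its **order** is $|\alpha|$. It is **dead** if the defect equals $J$.

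The value of a tower is cut into tiles as follows. A horizontal letter $x$ with address $\alpha$ contributes $\varphi_\alpha(x)$. If the defect exceeds $J$, we subdivide this word into dead tiles.

A word is **legal** if it is a non-empty subword of a product of two tiles. Every legal word $V$ is the value of a tower $\sigma_V$ of length at most $C\ln(2|V|)$, all of whose addresses have defect at most $J$. To obtain it for a subword of $\varphi_\alpha(x)$, put the complete cells of $\varphi_{\alpha_1}$ in one arch, leave fewer than $2L$ letters outside, and repeat inside the arch.

A **link** is a path whose value is a positive word. It is **irreducible** if it is not a concatenation of two links. Suppose a path is cut into links, and call their endpoints **marks**. The marks lie, in order, on the segment spelt by the value. We call the path **regular** if this segment can be cut into tiles so that each tile of order $k$ contains a mark at distance at least $\lfloor L^{k-1}\rfloor$ from both of its ends.

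For a regular path, we always arrange two further properties. First, the links are irreducible; this is achieved by adding marks. Their values are then legal, since a link meets at most two tiles. Second, the tiles are those of a reduced tower. To achieve this, write each tile as $t_\alpha xt_\alpha^{-1}$, then repeatedly cancel $t_c^{-1}t_c$ and replace $\varphi_c(x)$ by $t_cxt_c^{-1}$. Each replacement either keeps the tiles or merges $L$ of them into one, and this preserves regularity.

A **forward detour** is an irreducible link with at least two steps and a legal value $V$. A **backward detour** is a non-empty path of value $V^{-1}$, with $V$ legal or empty. Every detour contains a light step, and every non-empty path of heavy steps is regular. So a detour can be written
$$\omega=\omega^0s_1\omega^1\cdots s_m\omega^m,\qquad m\ge1,$$
where the $s_i$ are light steps and the $\omega^i$ are regular or empty. Fix such a decomposition with $m$ minimal, and fix links and a reduced tower $\sigma_i$ for each non-empty $\omega^i$. The **skeleton** of $\omega$ is the word
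$$\Sigma=\sigma_0s_1\sigma_1\cdots s_m\sigma_m,$$
with the letters $s_i$ flagged. Let $\Lambda$ be its length and $D$ its number of dead tiles. Let $Y$ be the sum of $m$, of $|V|$, and of the lengths of the values of the $\sigma_i$.

There are at most $\Lambda+D$ tiles. There are at most $D$ arches of defect greater than $J$, because those of defect $J+i$ are disjoint and contain at least $L^i$ dead tiles each.

**Proposition 5.1.** *Every skeleton satisfies $\Lambda\le C(\ln(2+|V|)+Jm+D)$.*

**Proposition 5.2.** *For every skeleton there is $j\ge0$ such that $j$ of the steps $s_i$ are $t_{c_1}^{\pm1},\dots,t_{c_j}^{\pm1}$, in some order, and*
$$Y\le C_J\,L^{2j}e^{C\sqrt m}(1+D)^C.$$

### 5.2. Proof of Proposition 5.1

Replace each tower by a geodesic, and apply Lemma 3.4 to the resulting broken geodesic, which has at most $3m$ sides. Ladders involving a step $s_i$ have total length at most $2m$; we add them to the exceptional set.

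By Lemma 3.3 and the Morse lemma, each geodesic maps to its tower by a non-decreasing map which moves points by at most $C$. A ladder thus gives a subword $\tau$ of some $\sigma_j$ and a subword $\tau'$ of some $\sigma_i$, with $i<j$, which fellow travel in opposite directions. Different ladders give non-overlapping subwords. The **rise** of the ladder is the final height of $\tau$ minus its minimal height.

*Step 1: the rises control the inward length.* Let $y$ precede $y'$ on $\tau$. The corresponding points of $\tau'$ come in the reverse order, and $\operatorname{pos}$ is non-decreasing along towers. Hence
$$\operatorname{pos}(y')-\operatorname{pos}(y)\le CL^{\max(\operatorname{ht}y,\operatorname{ht}y')}.$$
The left side is the sum of $L^{\operatorname{ht}}$ over the horizontal letters between $y$ and $y'$. Every local maximum of the height carries such a letter. We deduce two facts.

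(a) Between $y$ and $y'$, the height is at most $\max(\operatorname{ht}y,\operatorname{ht}y')+C$.

(b) Any subword of $\tau$ has length at most $C(1+\text{the oscillation of its height})$. Indeed, take $y,y'$ to be the first and last points of a given height $h$. This bounds the number of horizontal letters at height $h$, and the number of passages between heights $h$ and $h+1$.

It follows that, for fixed constants,
$$|\tau|\le C'\big(2\,\mathrm{rise}+\operatorname{ht}(\text{start of }\tau)-\operatorname{ht}(\text{end of }\tau)\big)+C.$$
Sum this over the ladders in one inward part. The height differences telescope, up to the exceptional set and a bounded error for each ladder. A tower never goes below its starting height. The total inward length is therefore at most $C(m+\sum\mathrm{rise})$.

*Step 2: bounding a rise.* After its lowest point, $\tau$ opens a chain of nested arches, as many as the rise, and does not close them. Since $\tau'$ fellow travels with $\tau$, it closes a chain of nested arches of $\sigma_i$ over the same edges, except for at most $C$ edges at the two ends.

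Let $\Delta$ be the number of arches of defect greater than $J$ in these two chains. At most $2J$ further edges carry an arch of non-zero defect. The remaining edges form a chain along which both addresses are prefixes of $\mathbf c$. If the two addresses have different lengths, (2.1) bounds the length of this chain by $10\min(|\sigma_i|,|\sigma_j|)^{1/2}$. If they are equal, Step 3 bounds it by $C$. Thus
$$\mathrm{rise}\le C\big(J+\min(|\sigma_i|,|\sigma_j|)^{1/2}\big)+\Delta.$$
The numbers $\Delta$ sum to at most $2D$. By item 3 of Lemma 3.4, the square roots sum to at most $2\sum|\sigma_i|^{1/2}\le C\sqrt{m\Lambda}$. Item 1 of that lemma and Lemma 3.3 now give
$$\Lambda\le C\big(\ln(2+|V|)+Jm+D+\sqrt{m\Lambda}\big),$$
which proves the proposition.

*Step 3: equal addresses.* Suppose that both towers have the address $c_1\dots c_k$ for $k$ in a long interval. Let $z_k$ be the point of $\sigma_i$ just before it closes the arch of level $k$. Let $z_k'$ be the point of $\sigma_j$ just after it opens the arch of level $k$. They lie in the same node.

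By (a), the height on $\tau$ is non-decreasing up to a constant after its lowest point. By (b), points of this part with comparable heights are at bounded distance. So $z_k$ and $z_k'$ are at bounded distance, and $g_k=z_k^{-1}z_k'\in F$ has bounded length.

Let $u_k$ be the value of $\sigma_i$ between the closing letters of levels $k$ and $k-1$. Let $v_k$ be the value of $\sigma_j$ between the opening letters of levels $k-1$ and $k$. These words are positive or empty, and
$$\varphi_{c_k}(g_k)=u_k\,g_{k-1}\,v_k.$$
The number of negative letters in $g_k$ is thus at most $1/L$ times that in $g_{k-1}$. After a bounded number of levels, there are none.

From then on, $u_k$ is a prefix of $\varphi_{c_k}(g_k)$. Apply Lemma 3.2 to the arch of level $k$ followed by the part of $\sigma_i$ with value $u_k$. It shows that this part contains no arch. It contains no cell either, so $|u_k|<L$. The same holds for $v_k$. Hence $L|g_k|\le2L-2+|g_{k-1}|$, and after boundedly many more levels $|g_{k-1}|\le2$.

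Fix such a $k$, and put $\alpha=c_1\dots c_k$ and $\alpha'=c_1\dots c_{k-1}$. We claim that $\omega^is_{i+1}\cdots s_j\omega^j$ is regular. Its value is tiled by:

- the tiles of $\sigma_i$ up to $z_kt_\alpha^{-1}$;
- the new tiles $\varphi_\alpha(x)$, for the letters $x$ of $g_k$;
- the tiles of $\sigma_j$ from $z_k't_\alpha^{-1}$ on.

Keep the marks of $\omega^i$ up to $z_{k-1}t_{\alpha'}^{-1}$ and the marks of $\omega^j$ from $z_{k-1}'t_{\alpha'}^{-1}$ on, dropping one if two coincide. Each new tile consists of $L$ blocks of order $k-1$. All but at most two of them are old tiles whose marks we have kept. One of its second, third and fourth blocks therefore supplies the required mark. This proves the claim.

The merged path is not all of $\omega$, because it has a positive value and an interior mark. So we have decreased $m$ while keeping $m\ge1$, contrary to minimality. ∎

### 5.3. Proof of Proposition 5.2

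Close $\Sigma$ into a loop by appending $\sigma_V^{-1}$ for a forward detour, or $\sigma_V$ for a backward one. Let $\Lambda'$ be the length of this loop. Call an edge of the tree **free** if no step $s_i$ crosses it.

Let $\mathfrak e$ be a free edge with an arch over it. The bases of all the towers are connected by the steps $s_i$, so they all lie on the lower side of $\mathfrak e$. The excursions of the loop to the upper side are then exactly the arches over $\mathfrak e$. Their spans, together with the values of the lower excursions, form a closed path in a tree. By Lemma 3.1, the lower excursions contribute at most $\Lambda'$ letters. We conclude:

**(∗)** *Apart from at most $\Lambda'$ letters, each letter in a span of some $\sigma_i$ over $\mathfrak e$ also lies in a span of $\sigma_V$, and conversely. For a backward detour, all the spans over $\mathfrak e$ have total length at most $\Lambda'$.*

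Consider a tile of order $k$, with address $\alpha$. Its **spine** consists of the edges $\mathfrak e_1,\dots,\mathfrak e_k$ under the first $k$ arches containing it. Let $\mathfrak e_h$ be the first free edge of the spine, with $h=k+1$ if there is none. Then $h\le m+1$. We claim that
$$k\le h+C\big(J+\sqrt m+\ln(\Lambda'+D)\big).\tag{5.1}$$

First suppose the tile belongs to some $\sigma_i$. Put $h'=h+J+\lceil10\sqrt{m+1}\,\rceil$, and assume that $L^{k-1-h'}>\Lambda'$. The edge $\mathfrak e_{h'}$ is free. In the span over it, the tile has more than $\Lambda'$ letters on each side of its mark. By (∗), the detour is forward, and a span of $\sigma_V$ contains a letter of the tile on each side of the mark.

The base of $\sigma_V$ lies on the lower side of $\mathfrak e_h$. So the address of such an arch of $\sigma_V$ ends with $\alpha_h\dots\alpha_{h'}$. Both addresses have defect at most $J$. By (2.1) they have the same length, and hence they are equal. Descending to the common base, we find that the segment $V$ contains letters of the tile on both sides of the mark. The mark is thus an interior vertex of $V$, contradicting irreducibility. This proves (5.1) for the tiles of the $\sigma_i$.

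Now suppose the tile belongs to $\sigma_V$ and $h\le k$. It contributes $L^{k-h}$ letters to a span over $\mathfrak e_h$. By (∗), this number is at most $\Lambda'$ plus the total length of the spans of the $\sigma_i$ over $\mathfrak e_h$. Arches of defect greater than $J$ contribute at most $D$ letters to this length. The other letters come from at most $\Lambda+D$ tiles having the free edge $\mathfrak e_h$ in their spine. By the first case, each contributes at most $L^{C(J+\sqrt m+\ln(\Lambda'+D))}$ letters. This proves (5.1).

Apply (5.1) to a tile of maximal order $k$, and put $j=\max(0,h-1-J)$. The edges $\mathfrak e_1,\dots,\mathfrak e_j$ have labels $c_1,\dots,c_j$ and are crossed by steps $s_i$. Moreover,
$$Y\le(\Lambda'+D)L^k\le C_JL^je^{C\sqrt m}(\Lambda'+D)^C.$$
Proposition 5.1 gives $\Lambda'+D\le C_J\,m(1+D)\ln(2+Y)$. We absorb the power of $\ln(2+Y)$ into $\sqrt Y$ and square. ∎

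## 6. Construction of the critical weights

This section proves Proposition 2.1. We consider weights with
$$\nu(a)=2^{u_a},\qquad\nu(b)=2^{u_b},\qquad\nu(ab)=\nu(a)\nu(b),\qquad u\in[-2,2]^2,$$
and with all light steps of weight at most $\varepsilon$. We choose a constant $\eta$ first, then $J$, then $\varepsilon$. None of them depends on $\mathbf c$ or $P$.

### 6.1. The recursion on tiles

Fix $T\in\{1,2,\dots,\infty\}$. For a positive word $V$, let $G(V)$ be the total weight of the set of paths of value $V$ that can be cut into links of at most $T$ steps. Put $G(\emptyset)=1$. Let $K^+(V)$ and $K^-(V)$ be the total weights of the forward and backward detours with at most $T$ steps and values $V$ and $V^{-1}$. Consider the condition
$$G(V)<\infty,\qquad K^+(V)\le\eta|V|^{-3}G(V),\qquad K^-(V)G(V)\le\eta(1+|V|)^{-3},\tag{6.1}$$
for all legal $V$, the last inequality being required for empty $V$ too.

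**Lemma 6.1.** *For a suitable $\eta\in(0,1)$ depending only on $L$, condition (6.1) implies $|\log_2G(x)-u_x|\le1/2$ for $x\in\{a,b\}$, and*
$$\Big|\log_2\frac{G(UU')}{G(U)G(U')}-\chi\Big|\le\frac1{2L}$$
*whenever $U,U'$ are non-empty and $UU'$ is legal. Here $\chi=1$ if $U$ ends with $a$ and $U'$ begins with $b$, and $\chi=0$ otherwise.*

**Proof.** The first claim follows from $G(x)=\nu(x)+K^+(x)$.

Let $G^\circ(U)$ be the part of $G(U)$ carried by paths which reach $U$ only at their end, with $G^\circ(\emptyset)=1$. Any other path first reaches $U$ strictly inside a link. It then consists of a path counted by $G(U)$, a backward detour of value $V^{-1}$ for some suffix $V$ of $U$, and a path counted by $G(V)$. So $G^\circ(U)\ge(1-2\eta)G(U)$, and
$$G(UU')\ge G^\circ(U)G(U')\ge(1-2\eta)G(U)G(U').\tag{6.2}$$

Conversely, cut a path counted by $G(UU')$ into irreducible links. The paths with a mark at the junction of $U$ and $U'$ contribute at most $G(U)G(U')$. Those which straddle it by a forward detour contribute at most $C\eta\sum_h h\cdot h^{-3}\,G(UU')$, by (6.1) and (6.2). This settles the case $\chi=0$, with error $O(\eta)$.

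If $U=U_-a$ and $U'=bU_+$, the step $ab$ may also straddle the junction. It contributes at most $G(U_-)\nu(a)\nu(b)G(U_+)$. By the case $\chi=0$, this quantity equals $(1+O(\eta))G(U)G(U')$. Finally, $G(UU')\ge2G^\circ(U_-)\nu(a)\nu(b)G(U_+)$ gives the matching lower bound. ∎

Let $X_\alpha\in\mathbb R^2$ have coordinates $\log_2G(\varphi_\alpha(a))$ and $\log_2G(\varphi_\alpha(b))$. Let $M_c$ be the matrix whose $(x,y)$ entry counts the letters $y$ in $\varphi_c(x)$. Thus
$$M_0=\begin{pmatrix}2Q+1&L-2Q-1\\ Q&L-Q\end{pmatrix},$$
and $M_1$ is obtained by exchanging $a$ and $b$. In the maximum norm, $\|M_c^{-1}\|\le2/(Q+1)<1/500$.

Put $\pi_0=(-1,0)$ and $\pi_1=(0,-1)$. The numbers of occurrences of $ab$ in $\varphi_c(a)$ and $\varphi_c(b)$ form the vector $\pi_c-M_c\pi_c$. Since $\varphi_\alpha(y)$ begins and ends with $y$, Lemma 6.1 gives, whenever $\alpha c$ has defect at most $J$,
$$X_{\alpha c}-\pi_c=M_c(X_\alpha-\pi_c)+e,\qquad\|e\|\le1/2.\tag{6.3}$$

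We call $\nu$ **$(\mathbf c,T)$-balanced** if (6.1) holds and $\|X_{c_1\dots c_k}-\pi_{c_{k+1}}\|\le1/100$ for all $k\ge0$.

**Lemma 6.2.** *If $\nu$ is balanced, then $G(B)\le2$ for every tile $B$, and $G(B)\le2^{-L^{J-1}}$ if $B$ is dead. There is $A=A(J)$ such that $(2|V|)^{-A}\le G(V)\le(2|V|)^A$ for every legal $V$.*

**Proof.** For $c'\ne c$, both coordinates of $M_c(\pi_{c'}-\pi_c)$ are at most $-0.9L$. So at the first symbol where an address leaves $\mathbf c$, (6.3) makes both coordinates at most $-3$. After that, $\max X_{\alpha c}+2\le L(\max X_\alpha+2)$. This gives the upper bounds for tiles. Equation (6.3) also bounds $X_\alpha$ from below in terms of $J$. Finally, $V$ is a product of the at most $C\ln(2|V|)$ tiles of $\sigma_V$, and Lemma 6.1 applies. ∎

### 6.2. Summing over skeletons

In this subsection $\nu$ is balanced. Fix a cutoff $N$ and write $\|\omega\|=\min(|\omega|,N)$. Set
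$$\Theta_p=\sup_{V\text{ legal}}\frac{|V|^3}{G(V)}\sum_\omega\nu(\omega)\|\omega\|^p,$$
where $\omega$ runs over the irreducible links of value $V$ with at most $T$ steps. Then $\Theta_0\le9$, and each $\Theta_p$ is finite. For a skeleton, put
$$\operatorname{wt}(\Sigma)=\prod_{i=1}^m\nu(s_i)\prod_{\text{tiles }B}C_1G(B).$$

**Lemma 6.3.** *There are $C_1,C$, independent of $J$, such that for every $\Sigma$, every $k\ge0$ and all $p_1,\dots,p_k\ge0$,*
$$\sum_\omega\nu(\omega)\sum_{\omega_1,\dots,\omega_k}\prod_{i=1}^k\|\omega_i\|^{p_i}\le\operatorname{wt}(\Sigma)\prod_{i=1}^k\big(CY\Theta_{p_i}\big).$$
*Here $\omega$ runs over the detours with at most $T$ steps and skeleton $\Sigma$, and the $\omega_i$ run over distinct links of its regular parts.*

**Proof.** Call a link exposed if it is one of the $\omega_i$ or straddles a junction of two tiles. Fix the segments covered by the exposed links. The other links group into paths, each covering a subword $U$ of one tile, and each group contributes at most $G(U)$. An exposed link of value $V$ contributes at most $\Theta_p|V|^{-3}G(V)$, with $p=p_i$ or $p=0$.

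By Lemma 6.1, the product of all these factors $G$ is at most $\prod G(B)$, times a constant for each exposed link. It remains to sum over the positions. This gives $CY\sum_h h^{-3}\,\Theta_{p_i}$ for $\omega_i$, and $1+C\sum_h h\cdot h^{-3}\,\Theta_0$ for each junction. ∎

Let $Z_p$ be the supremum, over $V$ and over the two kinds of detours, of $\sum_\Sigma\operatorname{wt}(\Sigma)Y^{p+A+3}$. The sum is over the skeletons of detours of the given kind and value.

There are at most $16^\Lambda$ flagged words of length $\Lambda$. So each sum is at most the largest value of $32^\Lambda\operatorname{wt}(\Sigma)Y^{p+A+3}$. By Lemma 6.2 and Proposition 5.1,
$$32^\Lambda\operatorname{wt}(\Sigma)\le(2+|V|)^C\,C^{Jm}\,\big(C\,2^{-L^{J-1}}\big)^D\prod\nu(s_i),$$
with $C$ independent of $J$. **Fix $J$** so that $C\,2^{-L^{J-1}}\le1/2$. From now on, constants may depend on $J$.

We now use Proposition 5.2, together with $|V|\le Y$ and $j\le m$. Powers of $1+D$ are absorbed by $2^{-D}$, and $e^{C(p+1)\sqrt m}\le C_pe^m$. We obtain
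$$Z_p\le C_p\sup_\Sigma\Big(C^m\,L^{2pj}\prod_{i=1}^m\nu(s_i)\Big),\tag{6.4}$$
where $C$ does not depend on $p$. In particular $Z_0\le Z_1\le C\varepsilon$ when $\varepsilon$ is small.

**Lemma 6.4.** *If $\varepsilon$ is small enough, every balanced weight has the following properties.*

1. *Condition (6.1) holds with $\eta/2$ in place of $\eta$.*
2. *We have $\Theta_1\le C$, uniformly in $N$, $T$ and $\mathbf c$.*
3. *If $T=\infty$, then $\sum n\,\nu^{*n}(\mathrm{id})\le1/100$.*
4. *If $T=\infty$ and $Z_p<\infty$ for an integer $p$, then $\sum n^p\nu^{*n}(\mathrm{id})<\infty$.*

**Proof.** Lemma 6.3 with $k=0$ gives $K^\pm(V)\le Z_0(1+|V|)^{-A-3}$. With Lemma 6.2, this proves item 1.

For a detour, $\|\omega\|\le m+\sum\|\omega'\|$, where $\omega'$ runs over the links of its regular parts. Expand the $p$-th power, and separate the terms $\|\omega'\|^p$ from those in which every link has exponent less than $p$. Lemma 6.3 gives, for each skeleton,
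$$\sum_\omega\nu(\omega)\|\omega\|^p\le\operatorname{wt}(\Sigma)\Big(CY\Theta_p+C_pY^p(1+\Theta_{p-1})^p\Big).\tag{6.5}$$
Sum over the skeletons of forward detours and add the one-step links. We get
$$\Theta_p\le8+CZ_1\Theta_p+C_pZ_p(1+\Theta_{p-1})^p.$$
For $\varepsilon$ small we have $CZ_1\le1/2$, for all $p$ at once. By induction, $\Theta_p$ is bounded independently of $N$ as long as $Z_p<\infty$. This gives item 2.

Non-empty loops are backward detours. Summing (6.5) over their skeletons and letting $N\to\infty$ gives item 4. For $p=1$ it gives the bound $C\varepsilon$, and hence item 3. ∎

We **fix $\varepsilon$** as in the lemma, with also $C\varepsilon\le1$ for the constant in (6.4).

### 6.3. Existence of balanced weights

Given $P$, put $\theta=L^{-4P}$. Give weight $\varepsilon\theta$ to $t_0^{\pm1}$ and weight $\varepsilon$ to the other light steps. Only $u$ remains free.

**Lemma 6.5.** *For every $\mathbf c$ and every finite $T$, some $u$ gives a $(\mathbf c,T)$-balanced weight.*

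**Proof.** Multiply the light weights by a parameter $s\in[0,1]$. As $T$ is finite, each $G(V)$ is a positive continuous function of $(u,s)$, and only finitely many $K^\pm(V)$ can be non-zero. So the least constant $\mathcal E(u,s)$ that can replace $\eta$ in (6.1) is continuous, and $\mathcal E(u,0)=0$.

Put $e_0=X_\emptyset-u$. For $k\ge1$, let $e_k$ be the error term in (6.3) for $\alpha c=c_1\dots c_k$. Let $\hat e_k$ be obtained by truncating its coordinates to $[-1/2,1/2]$. Since $\|M_c^{-1}\|<1/500$, the equations
$$\hat X_{k-1}=\pi_{c_k}+M_{c_k}^{-1}\big(\hat X_k-\pi_{c_k}-\hat e_k\big),\qquad k\ge1,$$
have a unique solution in $[-2,2]^2$. It is continuous in $(u,s)$ and satisfies $\|\hat X_{k-1}-\pi_{c_k}\|\le1/100$. By Brouwer's theorem, the map
$$(u,s)\mapsto\Big(\hat X_0-\hat e_0,\ \min\big(1,\max(0,2-2\mathcal E(u,s)/\eta)\big)\Big)$$
has a fixed point in $[-2,2]^2\times[0,1]$.

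At this point $s\ne0$, since $\mathcal E(u,0)=0$. Hence $\mathcal E<\eta$. By Lemma 6.1, no error is truncated. So $X_\emptyset=\hat X_0$, and inductively $X_{c_1\dots c_k}=\hat X_k$. The weight is therefore balanced. Lemma 6.4 now gives $\mathcal E\le\eta/2$, and thus $s=1$. ∎

**Lemma 6.6.** *Suppose that $\nu_i$ is $(\mathbf c^i,T_i)$-balanced, with $T_i\to\infty$ (infinite values being allowed), and that $(\mathbf c^i,\nu_i)\to(\mathbf c,\nu)$. Then $\nu$ is $(\mathbf c,\infty)$-balanced.*

**Proof.** A word $V$ that is legal for $\mathbf c$ is legal for $\mathbf c^i$ when $i$ is large. A path counted by $G(V)$ with more than $N|V|$ steps has an irreducible link with more than $N$ steps. By item 2 of Lemma 6.4, such paths have total weight at most $C_V/N$, uniformly in $i$. Hence $G(V)$ converges to its value for $\nu$ and $T=\infty$. Fatou's lemma handles $K^\pm(V)$. ∎

### 6.4. Proof of Proposition 2.1

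Let $\mathcal K$ be the set of pairs $(\mathbf c,\nu)$ with $\nu$ as in Section 6.3 and $(\mathbf c,\infty)$-balanced. By Lemmas 6.5 and 6.6, it is compact and projects onto $\mathcal C$. Item 1 is part of Lemma 6.4.

Let $n_0(j)$ be the number of zeros in $c_1\dots c_j$. If $\mathbf c$ is expensive, then $n_0(j)\ge j/2-C_{\mathbf c}$. In (6.4) we have $\prod\nu(s_i)\le\varepsilon^m\theta^{n_0(j)}$, by Proposition 5.2. Therefore $Z_P<\infty$, and Lemma 6.4 gives item 3.

For item 2, let $\alpha=c_1\dots c_k$ and $V=\varphi_\alpha(a)$. Then $|V|=L^k$ and $G(V)\ge1/4$. A path of value $V$ with fewer than $L^{k/4}$ steps has an irreducible link whose value has at least $L^{3k/4}$ letters. By (6.1) and (6.2), these paths weigh at most
$$CL^k\sum_{h\ge L^{3k/4}}h^{-3}\,G(V)\le CL^{-k/2}G(V).$$
For large $k$, the other paths thus weigh at least $1/8$. Closing them with $t_\alpha a^{-1}t_\alpha^{-1}$ gives
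$$\sum_{n\ge L^{k/4}}\nu^{*n}(\mathrm{id})\ge\tfrac18\,\varepsilon^{2k+1}\theta^{2n_0(k)}.$$
If $\mathbf c$ is cheap, then $n_0(k)=o(k)$. Item 2 follows for any $P_0$ with $L^{P_0/4}\varepsilon^2>1$, and this choice does not depend on $P$. ∎

## Appendix A. Two geometric lemmas

**Proof of Lemma 3.3.** We define a cost on reduced words recursively. Write $g$ as a concatenation of factors, each of which is either a letter, of cost $1$, or a subword of some $\varphi_c(h)$, of cost $1+\operatorname{cx}(h)$. Let $\operatorname{cx}(g)$ be the least total cost. It does not increase on passing to subwords, so it is subadditive on $F$. Also $\operatorname{cx}(\varphi_c(h))\le1+\operatorname{cx}(h)$.

Let $g=u_0\varphi_{e_1}(h_1)u_1\cdots\varphi_{e_r}(h_r)u_r$ be either a single word $\varphi_c(h_1)$ or the value of a reduced tower (3.1). Suppose an optimal factorisation of $g$ has $s$ factors. We claim that
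$$\operatorname{cx}(g)\ge\sum_i\operatorname{cx}(h_i)+s/2.\tag{A.1}$$
Assign each cell of the $\varphi_{e_i}(h_i)$ to the leftmost factor sharing $3\ell$ letters with it, if there is one. By (R) and Lemma 3.2, the cells assigned to a factor of cost $1+\operatorname{cx}(h)$ correspond to a subword of a single $h_i$, which is also a subword of $h$. They cost at most $\operatorname{cx}(h)$. An unassigned cell costs $1$ as a letter of $h_i$, and it contains two whole factors to which no cell is assigned. Each factor thus has at least $1/2$ of its cost to spare, which proves (A.1).

In particular $\operatorname{cx}(h)\le\operatorname{cx}(\varphi_c(h))$. So the reductions in Britton's lemma do not increase the number of letters $t_c^{\pm1}$ plus the total cost of the syllables in $F$. Hence $\operatorname{cx}(g)$ is at most the length of $g$ in $H$.

For a reduced tower, Lemma 3.2 shows that each factor meets at most three outer arches and at most $8L$ letters of the $u_i$. So $2r+\sum|u_i|\le9Ls$. By (A.1) and induction, $|\sigma|\le18L\operatorname{cx}(g)$. This proves the lemma for whole towers.

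In a general subword, the unmatched letters $t_c^{\pm1}$ first go down and then go up. By Lemma 3.2, they do not backtrack in the tree. Their number is thus at most the distance between the endpoints. Delete the initial letters $t_c^{-1}$ and the final letters $t_c$, and complete the remaining unmatched letters to arches. We obtain a reduced tower or the empty word, and the general case follows. ∎

**Proof of Lemma 3.4.** Let $x_0,\dots,x_N$ be the vertices, and base Gromov products at $x_0$. Put $r_i=(x_{i-1},x_i)$. Define a function $r$ along the broken geodesic as follows. On the $i$-th side, it decreases at unit speed from $d(x_0,x_{i-1})$ to $r_i$, then increases at unit speed to $d(x_0,x_i)$. It differs from the distance to $x_0$ by at most $C$. The inward parts are those on which $r$ decreases, and item 1 follows.

Match an inward point $z$ of the $j$-th side with the last earlier point $z'$ such that $r(z')=r(z)$. Apart from finitely many points, this matching is injective and $z'$ lies in the increasing part of a side $i<j$. A maximal interval on which $i$ and $j$ are constant ends when $z$ reaches the minimum of side $j$, or when $z'$ reaches the minimum of side $i$. Charge it to that side. No side is charged more than twice.

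For a small $\kappa>0$, hyperbolicity gives the chain inequality
$$e^{-\kappa(y_0,y_k)}\le2\sum_he^{-\kappa(y_{h-1},y_h)}$$
for all $y_0,\dots,y_k$; see [GH, Chapter 7, §3]. Apply it to $z',x_i,\dots,x_{j-1},z$. It shows that $d(z,z')\le C$ whenever
$$\sum_{i<h<j}e^{-\kappa(r_h-r(z))}\le1.$$
The sum is monotone in $r(z)$, so these points form a subinterval of each matched interval. We take it as a ladder.

For each $h$ and each level $s\le r_h$, at most one matched pair at level $s$ encloses side $h$. The remaining points therefore have total length at most $\sum_h\int_{-\infty}^{r_h}e^{-\kappa(r_h-s)}\,ds=N/\kappa$. ∎

## Appendix B. A lower bound on every hyperbolic group

**Proof of Proposition 1.3.** For large $n$, put $f(n)=-\ln(\rho^{-n}p_n(\mathrm{id}))$. This sequence is non-negative, subadditive and $o(n)$.

Cut a loop of length $n$ into three nearly equal arcs. A geodesic lies within $C\ln n$ of any path of length at most $n$ with the same endpoints [BH, III.H.1.6]. Since triangles are thin, the three arcs contain points at mutual distance at most $C\ln n$. These points cut the loop into three parts, the longest of which has between $n/3$ and $2n/3+2$ steps.

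By admissibility, this part and its complement can each be closed into a loop using exactly $\lceil C'\ln n\rceil$ steps, of probability at least $n^{-C}$. There are polynomially many choices for the cutting times and the closing elements. So for large $n$ there are $n',n''\in[n/4,3n/4]$ with
$$n'+n''\ge n,\qquad f(n)\ge f(n')+f(n'')-C\ln n.$$
Thus $\tilde f(n)=f(n)-2C\ln n$ satisfies $\tilde f(n)\ge\tilde f(n')+\tilde f(n'')$ for large $n$.

If $\tilde f\ge1$ on all of $[N,4N]$ with $N$ large, induction gives $\tilde f(n)\ge n/(4N)$ for all $n\ge N$. This contradicts $f(n)=o(n)$, and proves the first assertion. Subtracting from $n$ an integer of $[n/8,n/2]$ given by that assertion, and repeating, writes $n$ as a sum of $O(\ln n)$ terms, each with $f=O(\ln n)$. Subadditivity gives the second assertion. ∎

**Question B.1.** Does $p_n(\mathrm{id})\ge\rho^nn^{-C}$ hold for all large $n$, for every finitely supported admissible walk on a hyperbolic group? Can the ratio limit property fail on the fundamental group of a closed hyperbolic $3$-manifold?
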